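\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\RR}{{\mathcal R}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Fall}{\operatorname{Fall}}
\newcommand{\ve}{{\varepsilon}}

\begin{document}

\title[Sharp rates in the rectifiability of harmonic measure]{Harmonic measure departs from the co-dimension one Hausdorff measure at a sharp rate where its Jones function diverges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Harmonic measure is rectifiable on any set of finite $\HH^n$ measure on which it is absolutely continuous. We prove a quantitative form of this theorem for arbitrary domains in $\R^{n+1}$. Let $\Theta=\omega(B(x,r))/r^n$, and let $J$ be the Jones square function of $\omega$ truncated at scale $r$. At almost every point where $J$ diverges there are arbitrarily small scales at which $\log\Theta\gtrsim\sqrt{J\log\log J}$ if $n=1$, and $|\log\Theta|\gtrsim\log J$ if $n\ge2$. Both rates are optimal. In the plane we also find the optimal tail estimate for $J$ on the set where $\Theta$ is bounded.
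\end{abstract}

\maketitle

\section{Introduction and notation}

Throughout, $\Omega\subset\R^{n+1}$, $n\ge1$, is a connected open set with non-polar complement, and $\omega=\omega^p$ is its harmonic measure with pole $p$. For $x\in\supp\omega$ we put
$$\Theta(x,r)=\frac{\omega(B(x,r))}{r^n},\qquad
\beta(x,r)^2=\inf_\Pi\frac1{\omega(B(x,r))}\int_{B(x,r)}\frac{\dist(y,\Pi)^2}{r^2}\,d\omega(y),$$
where $\Pi$ runs over all hyperplanes. Thus $\beta\le1$. The Jones function and its weighted version are
$$J(x,r)=\int_r^1\beta(x,t)^2\,\frac{dt}t,\qquad I(x,r)=\int_r^1\beta(x,t)^2\,\Theta(x,t)^2\,\frac{dt}t.$$
We write $J(x)=J(x,0)$, $I(x)=I(x,0)$ and $\M\omega(x)=\sup_{r>0}\Theta(x,r)$.

Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa and Volberg \cite{note,ahm} proved that $\omega|_E$ is $n$-rectifiable whenever $\HH^n(E)<\infty$ and $\omega|_E\ll\HH^n$. Equivalently, at almost every point outside the rectifiable part of $\omega$, the ratio $\Theta(x,r)$ is unbounded or tends to zero. Our main result says how fast it has to move.

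\begin{theorem}\label{main}
Let $\Omega\subset\R^{n+1}$ be any domain as above.
\begin{itemize}
\item[(a)] If $n=1$, then for $\omega$-a.e.\ $x$ with $J(x)=\infty$,
$$\limsup_{r\to0}\frac{\log\Theta(x,r)}{\sqrt{J(x,r)\log\log J(x,r)}}\ge c_0,$$
where $c_0>0$ is an absolute constant.
\item[(b)] If $n\ge2$, then $\limsup_{r\to0}\Theta(x,r)^2/I(x,r)>0$ for $\omega$-a.e.\ $x$ with $I(x)=\infty$. Consequently, for $\omega$-a.e.\ $x$ with $J(x)=\infty$,
$$\limsup_{r\to0}\frac{|\log\Theta(x,r)|}{\log J(x,r)}\ge\frac14.$$
\end{itemize}
\end{theorem}

In the plane we can also say how rectifiable the absolutely continuous part is.

\begin{theorem}\label{tail}
Let $n=1$, $\partial\Omega\subset B(0,1/2)$ and $p=\infty$. There is an absolute constant $C$ such that, for $M\ge2$ and $t>0$,
$$\omega\big(\{x:\M\omega(x)\le M,\ J(x)>t\}\big)\le C\,\frac{\log M}{\sqrt t}.$$
\end{theorem}

The three rates are sharp. In particular, the planar law fails in every higher dimension, even with $|\log\Theta|$ in place of $\log\Theta$.

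\begin{theorem}\label{sharp}
\textup{(a)} For the von Koch snowflake, the upper limit in Theorem \ref{main}(a) is finite $\omega$-a.e.

\textup{(b)} For all large $M$ and all $t\ge(\log M)^2$, the inequality of Theorem \ref{tail} is reversed, with another absolute constant, for some Jordan curve $\partial\Omega$.

\textup{(c)} For each $n\ge2$ there is a Cantor set in $\R^{n+1}$ whose complement satisfies $J(x,r)\approx\log(1/r)$ and $|\log\Theta(x,r)|\le C\log J(x,r)$ for $\omega$-a.e.\ $x$ and all $r<r(x)$.
\end{theorem}

The theorem of \cite{note,ahm} is a corollary. Under its hypotheses, $0<\limsup_{r\to0}\Theta(x,r)<\infty$ for $\omega$-a.e.\ $x\in E$. Theorem \ref{main} then gives $J(x)<\infty$ if $n=1$, and $I(x)<\infty$ if $n\ge2$. Rectifiability follows from \cite{AT} in the first case, and from \cite{GS,NToV} in the second. We do not determine the best values of the constants $c_0$ and $1/4$.

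The law of the iterated logarithm entered the subject with Makarov \cite{Ma1}. He proved that in simply connected planar domains $\omega$ is absolutely continuous with respect to the Hausdorff measure with gauge
$$h_C(r)=r\exp\Big(C\sqrt{\log\tfrac1r\,\log\log\log\tfrac1r}\Big)$$
if $C$ is large, and that it can be singular if $C$ is small. Jones \cite{Jo} obtained such singularity for simply connected domains under a uniform non-flatness condition, and Przytycki, Urba\'nski and Zdunik \cite{PUZ} obtained it for conformal repellers. Bishop and Jones \cite{BJ} related $\beta$-numbers to the derivative of the Riemann map. For arbitrary planar domains, Jones and Wolff \cite{JW} showed that $\dim\omega\le1$, and Wolff \cite{W1} that $\omega$ lives on a set of $\sigma$-finite length. Theorem \ref{main}(a) needs no connectivity of the boundary, no capacity density and no uniformity in the non-flatness. For instance, in any planar domain it makes $\omega$ singular with respect to $\HH^{h_C}$, for $C<c_0\sqrt\delta$, on the set where $\liminf_{r\to0}J(x,r)/\log(1/r)\ge\delta$.

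The theorem of \cite{note,ahm} has since been extended to elliptic measures, see for example \cite{PPT}. Quantitative versions were proved under scale invariant hypotheses of $A_\infty$ type \cite{HLMN,MT}, and for lower content regular boundaries \cite{Az}. For arbitrary open sets, Lloret and Tolsa \cite{LT} recently showed that $\Theta(x,\cdot)$ is not almost monotone at typical points of zero density. The first assertion of Theorem \ref{main}(b) is a fairly short consequence of the work of D\k{a}browski and Tolsa \cite{DT}. Most of our effort goes into the planar results and into Theorem \ref{sharp}(c).

It remains to fix notation and quote two results. Let $u$ be the Green function with pole $p$, extended by zero and made upper semicontinuous. Away from $p$ it is nonnegative and subharmonic, with $\Delta u=\omega$. It vanishes on $\partial\Omega$ outside a polar set, hence $\omega$-a.e. Let $N(x,r)$ be its mean over $\partial B(x,r)$, with $N(x,0)=u(x)$. For balls away from $p$,
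\begin{gather}
N(x,r)-N(x,s)=c_n\int_s^r\Theta(x,t)\,dt,\qquad 0\le s<r,\label{jensen}\\
\sup_{B(x,9r/10)}u\lesssim N(x,r),\qquad \omega(B(x,r))\lesssim r^{n-1}\sup_{B(x,2r)}u.\label{sub}
\end{gather}
For a measure $\nu$ and a ball $B$ let
$$\RR\nu(x)=\int\frac{x-y}{|x-y|^{n+1}}\,d\nu(y),\qquad
\gamma_\nu(B)=\nu(B)\,\inf_\Pi\int_B\dist(y,\Pi)^2\,d\nu(y).$$
Then $\gamma_\nu(B)$ increases with $B$, and $\beta(x,t)^2\Theta(x,t)^2=t^{-2n-2}\gamma_\omega(B(x,t))$.

\begin{theorem}[\cite{DT}; for $n=1$ see also \cite{AT}]\label{thDT}
If $\nu\ge0$ has a smooth compactly supported density and $\nu(B(x,t))\le\theta t^n$ for all $x$ and $t$, then
$$\iint_0^\infty\frac{\gamma_\nu(B(x,t))}{t^{2n+2}}\,\frac{dt}t\,d\nu(x)\lesssim\|\RR\nu\|_{L^2(\nu)}^2+\theta^2\|\nu\|.$$
\end{theorem}

\begin{lemma}[Bourgain \cite{Bo}]\label{bourgain}
Let $s>n-1$, let $B$ be a closed ball of radius $r$, and let $F$ be compact. Brownian motion started in $2B$ hits $F$ before leaving $3B$ with probability at least $c(n,s)\,r^{-s}\HH^s_\infty(F\cap B)$.
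\end{lemma}

This form of the lemma follows by comparing the hitting probability with the Green potential in $3B$ of a Frostman measure on $F\cap B$.

\section{Smoothing at a variable scale. Two estimates for the Green function}

Let $B$ be a ball of radius $r$ with $p\notin4B$. We call $\rho:3B\to(0,r/10]$ \emph{admissible} if it is $\frac1{10}$-Lipschitz and bounded away from zero, and we set
$$D_\rho(x)=\frac1{\rho(x)}\sup_{B(x,8\rho(x))}u.$$
This section uses only that $u\ge0$ is subharmonic in $4B$ and $\Delta u=\omega$, so we may rescale freely. Fix a smooth radial probability density $\phi$ supported in the unit ball, and let $\phi_x(y)=\rho(x)^{-n-1}\phi((y-x)/\rho(x))$.

\begin{lemma}\label{smooth}
Suppose that $r=1$, that $u\le1$ on $4B$, and that $\rho$ is admissible. There is a smooth $v\ge0$ on $3B$ such that $\Delta v=\int_{3B}\phi_x\,d\omega(x)$, $v\lesssim1$ on $\frac52B$, $\int_{2B}|\nabla v|^2\lesssim1$, and
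\begin{equation}\label{grad}
|\nabla v|\lesssim D_\rho(x)\quad\text{on }B(x,\rho(x)),\qquad x\in\tfrac52B.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal E$ be the fundamental solution of $-\Delta$ and let $k_x=\mathcal E(\cdot-x)-\mathcal E*\phi_x$. Then $k_x\ge0$ vanishes off $B(x,\rho(x))$, has integral $c\rho(x)^2$, and satisfies $\Delta k_x=\phi_x-\delta_x$. Hence $v=u+\int_{3B}k_x\,d\omega(x)$ has the stated Laplacian, and it agrees a.e.\ in $3B$ with a smooth function. Since $\omega(3B)\lesssim1$, we have $\int_{3B}v\lesssim1$. Subharmonicity and Caccioppoli's inequality give the bounds for $v$ and for $\int_{2B}|\nabla v|^2$.

Fix $x\in\frac52B$ and write $\rho=\rho(x)$, $D=D_\rho(x)$. If $B(x',\rho(x'))$ meets $B(x,2\rho)$, then $|x'-x|<4\rho$ and $\rho(x')\approx\rho$. By \eqref{sub}, $\omega(B(x,4\rho))\lesssim\rho^nD$. So on $B(x,2\rho)$ we have $0\le\Delta v\lesssim D/\rho$, and the mean of $v$ there is $\lesssim\rho D$. The interior gradient estimate yields \eqref{grad}.
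\end{proof}

\begin{lemma}\label{beta}
If $\rho$ is admissible, $u\le Mr$ on $4B$ and $D_\rho\le M$ on $3B$, then
$$\int_B\int_{\rho(x)}^{r/10}\beta(x,t)^2\,\Theta(x,t)^2\,\frac{dt}t\,d\omega(x)\lesssim M^2\omega(3B).$$
\end{lemma}

\begin{proof}
We may take $r=M=1$. Let $0\le\eta\le1$ be a smooth cutoff supported in $\frac52B$ and equal to $1$ on $2B$. Put
$$\nu=\eta\,\Delta v=\Delta(\eta v)-2\nabla\eta\cdot\nabla v-v\Delta\eta.$$
Since $v$ and $\nabla v$ are bounded on $\frac52B$, this formula gives $\|\RR\nu\|_\infty\lesssim1$. As $\operatorname{div}\RR\nu=c\nu$, we also get $\nu(B(x,t))\lesssim t^n$. Moreover $\|\nu\|\le\omega(3B)$.

Let $x\in B$, $\rho(x)\le t\le1/10$ and $y\in B(x,\rho(x))$. For $x'\in B(x,t)$, the support of $\phi_{x'}$ lies in $B(y,4t)\cap2B$, and $\dist(x',\Pi)^2\le\int\dist(\cdot,\Pi)^2\phi_{x'}$ by convexity. Therefore $\gamma_\omega(B(x,t))\le\gamma_\nu(B(y,4t))$. Integrate this against $t^{-2n-3}\phi_x(y)\,dt\,dy\,d\omega(x)$ and apply Theorem \ref{thDT}.
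\end{proof}

The second estimate is special to the plane. It descends from the lower bound for $\int\log|\nabla u|\,d\omega$ of Carleson \cite{Ca} and Jones and Wolff \cite{JW}. We derive it from the Gauss--Bonnet formula, which localizes well and allows subharmonic functions.

\begin{lemma}\label{entropy}
Let $n=1$, let $\rho$ be admissible and let $u\le U$ on $4B$. Then
$$\int_B\log^-\frac{rD_\rho}U\,d\omega\le\int_{3B}\log^+\frac{rD_\rho}U\,d\omega+CU.$$
\end{lemma}

\begin{proof}
Take $r=U=1$ and $v$ as in Lemma \ref{smooth}. Choose a disc $B'=sB$, with $\frac32\le s\le2$, such that $\int_{\partial B'}|\nabla v|^2\lesssim1$. Where $\nabla v\ne0$, put $e=\nabla v/|\nabla v|$ and $\kappa=\operatorname{div}e$, so that $\nabla^2v(e,e)=\Delta v-\kappa|\nabla v|$. Apply the divergence theorem to $\frac12\log(|\nabla v|^2+\ve)\nabla v$, let $\ve\to0$, and use the coarea formula. This gives
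$$\int_{B'}\Delta v\,\log|\nabla v|\ge-\int_{\partial B'}|\nabla v|\,\big|\log|\nabla v|\big|-\int_{B'}\Delta v+\int_\R\int_{\{v=t\}\cap B'}\kappa\,d\HH^1dt.$$
The first two terms on the right are at least $-C$.

Almost every $t$ is a regular value of both $v$ and $v|_{\partial B'}$. For such $t$, the set $\{v\le t\}\cap\overline{B'}$ is piecewise smooth and has $m_t=\#(\{v=t\}\cap\partial B')$ corners. By the maximum principle its components are simply connected. So, unless the set is empty, the total turning of its boundary is at least $2\pi$. The arcs of $\partial B'$ contribute at most $2\pi$, and each corner at most $\pi$. Hence the inner integral above is at least $-\pi m_t$. Since $\int m_t\,dt\le\int_{\partial B'}|\nabla v|\lesssim1$, we obtain $\int_{B'}\Delta v\log|\nabla v|\ge-C$.

Finally, $w(x)=\int_{B'}\phi_x$ takes values in $[0,1]$, equals $1$ on $B$, and vanishes off $\frac52B$. By \eqref{grad}, $\int w\log(CD_\rho)\,d\omega\ge-C$. As $\omega(3B)\lesssim1$, the lemma follows.
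\end{proof}

\section{David--Mattila cells, thick and thin cells}\label{cells}

In Sections \ref{cells}--\ref{plane} we have $n=1$. As in \cite{note,ahm}, we work with the lattice of David and Mattila. Fix a large disc $B_0$ and let $W=\supp(\omega|_{B_0})$. We apply the following lemma to $\omega|_{B_0}$, and we only use cells $Q$ with $200B(Q)\subset B_0\setminus\{p\}$.

\begin{lemma}[{\cite[Theorem 3.2 and Lemma 5.31]{DM}}]\label{DM}
There are absolute constants $C_0>1$ and $A_0>5000C_0$, and nested Borel partitions $\DD_k$, $k\ge0$, of $W$, with these properties.
\begin{enumerate}
\item Each $Q\in\DD_k$ has a disc $B(Q)=B(z_Q,r(Q))$, with $z_Q\in W$ and $A_0^{-k}\le r(Q)\le C_0A_0^{-k}$, such that $W\cap B(Q)\subset Q\subset28B(Q)$. The discs $5B(Q)$, $Q\in\DD_k$, are disjoint.
\item $\omega(\{x\in Q:\dist(x,W\setminus Q)<A_0^{-k-l}\})\le2^{-l}\omega(90B(Q))$ for $Q\in\DD_k$ and $l\ge0$.
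\item Call $Q$ \emph{doubling} if $\omega(100B(Q))\le C_0\omega(B(Q))$. If $P$ lies $j$ generations below $Q$ and no cell strictly between them is doubling, then $\omega(100B(P))\lesssim A_0^{-10j}\omega(100B(Q))$.
\end{enumerate}
\end{lemma}

Cells of different generations are regarded as different, and $P\subset Q$ means that $P$ is $Q$ or a descendant of $Q$. A proper descendant satisfies $r(P)\le r(Q)/5000$ and $100B(P)\subset29B(Q)$. A cell has $\lesssim A_0^{2j}$ descendants $j$ generations below it. So by (3),
\begin{equation}\label{gap}
\omega(\{x\in Q:\text{none of the next $j$ cells containing $x$ is doubling}\})\lesssim A_0^{-8j}\omega(100B(Q)).
\end{equation}
In particular, almost every point lies in infinitely many doubling cells.

For a doubling cell we set
$$\ell(Q)=60\,r(Q),\quad U(Q)=\sup_{90B(Q)}u,\quad D(Q)=\frac{U(Q)}{r(Q)},\quad\Theta(Q)=\frac{\omega(Q)}{r(Q)}.$$
By \eqref{sub}, $\omega(100B(Q))\lesssim\sup_{2B(Q)}u$. With \eqref{jensen} this gives $U(Q)\lesssim N(z_Q,100r(Q))\lesssim\sup_{2B(Q)}u$. Hence
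\begin{equation}\label{comp}
\omega(Q)\lesssim U(Q)\approx N(x,\ell(Q))\qquad\text{for all }x\in Q.
\end{equation}

Given a doubling cell $R$, let $\PP_R=\omega|_R/\omega(R)$, with expectation $\E_R$. Let $R=Q_0\supset Q_1\supset\cdots$ be the successive doubling cells containing $x$. They generate a filtration $(\mathcal F_k)$, and the conditional law of $x$ given $Q_k=Q$ is $\PP_Q$. Let $\ell_k=\ell(Q_k)$, and let $g_k$ be the number of generations from $Q_k$ to $Q_{k+1}$. We shall compare the adapted processes
$$X_k=\log D(Q_k)\quad\text{and}\quad\Sigma_k=\sum_{i<k}b_i,\qquad\text{where }\ b_k=\sup_{y\in Q_{k+1}}\int_{\ell_{k+1}}^{\ell_k}\beta(y,t)^2\,\frac{dt}t.$$
Note that $b_k\lesssim g_k$, and that $\E_R(g_k\,|\,\mathcal F_k)\lesssim1$ by \eqref{gap}.

For $\ell_{k+1}\le t\le\ell_k$, property (3) gives $\omega(B(x,t))\lesssim(t/\ell_k)^{10}\omega(Q_k)$. Therefore
\begin{gather}
\Theta(Q_{k+1})\lesssim A_0^{-9g_k}\Theta(Q_k),\label{decay}\\
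N(x,t)-N(x,\ell_{k+1})\lesssim(t/\ell_k)^{10}\omega(Q_k),\qquad\ell_{k+1}\le t\le\ell_k.\label{incr}
\end{gather}

A doubling cell is \emph{thick} if $U(Q)\le C_1\omega(Q)$, and \emph{thin} otherwise. We fix the absolute constant $C_1$ so large that, by \eqref{comp} and \eqref{incr}, $N(x,\ell_{k+1})\ge\frac12N(x,\ell_k)$ whenever $Q_k$ is thin. Since $\ell_{k+1}\le\ell_k/4$, it follows that
\begin{equation}\label{thin}
D(Q_{k+j})\gtrsim2^jD(Q_k)\qquad\text{if $Q_k,\dots,Q_{k+j-1}$ are thin.}
\end{equation}
This estimate takes the place of a capacity density condition.

\begin{lemma}\label{stop}
Let $\mathcal P$ be a finite nonempty family of doubling cells contained in the doubling cell $R$. Suppose that $D(Q)\le M$ whenever $Q$ is doubling and $P\subset Q\subset R$ for some $P\in\mathcal P$. Put
$$d(x)=\min_{P\in\mathcal P}\big(r(P)+\dist(x,P)\big).$$
Then for $x\in31B(R)$ we have $d(x)\le60r(R)$ and $\sup_{B(x,d(x)/2)}u\lesssim Md(x)$.
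\end{lemma}

\begin{proof}
The first bound is clear. If $d(x)\ge r(R)$, the supremum is at most $U(R)\le Md(x)$. Otherwise let $P$ attain the minimum, and take $y\in P$ with $|x-y|\le d(x)$. By \eqref{comp} and \eqref{incr}, $N(y,t)\lesssim Mt$ for $\ell(P)\le t\le\ell(R)$. Choose $t=60d(x)$ and use \eqref{sub}.
\end{proof}

\section{Falls of the density. The estimate of $\beta$ on doubling cells}

Let $\Fall(L,K)$ be the event that, for some $k$, we have $X_k<X_0-L$ and $X_i\le X_0+K$ for all $i<k$. We first show that, up to constants, $X_k$ obeys the gambler's ruin estimates for a fair game.

\begin{lemma}\label{ruin}
There are absolute constants $L_0\ge1$, $C$ and $c>0$ such that, for every doubling cell $R$, all $L\ge L_0$ and all $K\ge1$,
$$\PP_R(\Fall(L,K))\le\min\Big(\frac{CK}L,\ 1-\frac cK\Big).$$
\end{lemma}

\begin{proof}
Suppose first that $R$ is thick. By Lemma \ref{DM}(2), half of the mass of $R$ lies at distance at least $3\ve_1r(R)$ from $W\setminus R$, for an absolute $\ve_1\in(0,1)$. So there is a disc $B_*$ of radius $\ve_1r(R)$, centered in $R$, such that $W\cap3B_*\subset R$ and $\omega(B_*)\ge c_1\omega(R)$.

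The event $\Fall(L,K)$ is the disjoint union of the cells $Q_k$ at which the fall first occurs. Let $\mathcal P$ be a finite subfamily of these cells, and let $G$ be its union. It is enough to estimate $\PP_R(G)$. Let $d$ be as in Lemma \ref{stop} and put $\rho=\ve_1d/600$. This function is admissible for every disc $B$ centered in $R$ with radius $r\in[\ve_1r(R),r(R)]$. By Lemma \ref{stop}, the function $h=\log(rD_\rho/U(R))$ satisfies $h\le K+C$ on $3B$.

For $x\in P\in\mathcal P$ we have
$$\delta(x):=\min\big(r(P),\dist(x,W\setminus P)\big)\le d(x)\le r(P).$$
Hence $D_\rho(x)\lesssim U(P)/\delta(x)$, and so $h(x)\le-L+C+\log(r(P)/\delta(x))$. Since $P$ is doubling, Lemma \ref{DM}(2) gives $\int_P\log(r(P)/\delta)\,d\omega\lesssim\omega(P)$. Also $\omega(3B)+U(R)\lesssim\omega(R)$. Thus Lemma \ref{entropy} yields
\begin{equation}\label{game}
L\,\omega(B\cap G)\le K\,\omega(3B\setminus G)+C\omega(R).
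\end{equation}
Covering $R$ by boundedly many discs of radius $r(R)$, we get $\PP_R(G)\lesssim K/L$. Next take $B=B_*$ and put $q=1-\PP_R(G)$. Then \eqref{game} gives $L(c_1-q)\le Kq+C$. If $L$ exceeds an absolute constant, this forces $q\ge c_1/2$ or $Kq\ge1$. Both bounds follow.

For a general $R$, let $Q_\sigma$ be the first thick cell. By \eqref{thin}, $X_k\ge X_0-C_2$ for $k\le\sigma$. If $L>C_2$, the event $\Fall(L,K)$ therefore implies that $\sigma<\infty$ and that $\Fall(L-C_2,K+C_2)$ occurs for the process started at $Q_\sigma$. It remains to condition on $Q_\sigma$.
\end{proof}

Next we show that little non-flatness can accumulate while $X_k$ stays nearly constant.

\begin{lemma}\label{tree}
Let $R$ be doubling and let $\tau=\inf\{k:|X_k-X_0|>2L_0\}$. Then $\E_R\Sigma_\tau\lesssim1$.
\end{lemma}

\begin{proof}
Multiplying $u$ and $\omega$ by a constant, we may assume that $D(R)=1$. For $k<\tau$ we then have $\Theta(Q_k)\lesssim D(Q_k)\approx1$. We shall choose absolute constants $m$, $\delta$ and $g$, in this order. Let $\sigma=\inf\{k:\Theta(Q_k)<\delta\}$. We split the indices $k<\tau$ into three classes.

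\emph{Indices with $k\ge\sigma$.} We claim that $\tau\le\sigma+m$. By \eqref{decay}, $\Theta(Q_k)\le C^m\delta$ for $\sigma\le k\le\sigma+m$. If $\tau>\sigma+m$ and $\delta$ is small, all these cells are thin. Then \eqref{thin} gives $2^m\lesssim1$, which is false for large $m$. Since $\E_R(b_k\,|\,\mathcal F_k)\lesssim1$, this class contributes at most $Cm$.

\emph{Indices with $k<\sigma$ and $g_k>g$.} For such an index, consider the cell $S$ that contains $Q_{k+1}$ and lies $g$ generations below $Q_k$. Let $\mathcal S$ be the family of all cells obtained in this way. By \eqref{gap}, the class contributes at most
$$\frac{Cg}{\omega(R)}\sum_{S\in\mathcal S}\omega(100B(S)).$$
These discs lie in $100B(R)$, so it suffices to show that they have bounded overlap.

Within one generation this is clear. Suppose that $100B(S)$ meets $100B(S')$, where $S,S'\in\mathcal S$ and $S'$ is at least $g$ generations younger than $S$. Let $\widehat S$ be the parent of $S$, and let $S''$ be the ancestor of $S'$ in the generation of $S$. Then $100B(S'')\subset100B(\widehat S)$. There is a doubling cell $Q$ with $S'\subset Q\subset S''$, and the largest one has $\Theta(Q)\ge\delta$ by the definition of $\mathcal S$. Using Lemma \ref{DM}(3) twice, we find
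$$\delta\lesssim\frac{\omega(100B(S''))}{r(S'')}\lesssim\frac{\omega(100B(\widehat S))}{r(\widehat S)}\lesssim A_0^{-9g}.$$
This is false for large $g$. So the overlap is at most $Cg$.

\emph{Indices with $k<\sigma$ and $g_k\le g$.} The indices $k=0$ and $k=\sigma-1$ contribute at most $Cg$. For the others, $\Theta(Q_{k+1})\ge\delta$ and $\ell_{k+1}\approx\ell_k$. If $y\in Q_{k+1}$ and $\ell_{k+1}\le t\le\ell_k$, then $\Theta(y,t)\gtrsim1$ and $B(y,t)\subset B(x,2\ell_k)$. By the monotonicity of $\gamma_\omega$,
$$b_k\lesssim\int_{2\ell_k}^{3\ell_k}\beta(x,t)^2\,\Theta(x,t)^2\,\frac{dt}t.$$
Take any finite family $\mathcal P$ of cells $Q_k$ with $1\le k<\tau$. Let $\rho=d/600$, with $d$ as in Lemma \ref{stop}, so that $D_\rho\lesssim1$ on $31B(R)$. The sets $P\times[2\ell(P),3\ell(P)]$, $P\in\mathcal P$, are disjoint and lie in $\{(x,t):x\in R,\ \rho(x)\le t\le r(R)/10\}$. Apply Lemma \ref{beta} to boundedly many discs of radius $r(R)$ that are centered in $R$ and cover it. We see that the integral of $\beta^2\Theta^2\,\frac{dt}t\,d\omega$ over these sets is $\lesssim\omega(R)$. Letting $\mathcal P$ increase finishes the proof.
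\end{proof}

\section{Planar harmonic measure: its Jones function and its density}\label{plane}

Let $T(a)=\inf\{k:X_k>a\}$ and $\Sigma(a)=\Sigma_{T(a)}$, where $T(a)=\infty$ is allowed. The last two lemmas lead to the central estimate.

\begin{theorem}\label{key}
For every doubling cell $R$, all $K\ge1$ and all $t>0$,
$$\PP_R\big(\Sigma(X_0+K)>t\big)\lesssim K/\sqrt t.$$
\end{theorem}

\begin{proof}
We may assume that $X_0=0$ and that $\Lambda:=\sqrt t\ge L_0K$. Let $\zeta$ be the exit time of $X_k$ from $[-\Lambda,K]$. By Lemma \ref{ruin}, $\PP_R(\zeta<T(K))\lesssim K/\Lambda$. By Markov's inequality it is then enough to prove that $\E_R\Sigma_\zeta\lesssim K\Lambda$.

Put $\tau_0=0$ and $\tau_{j+1}=\inf\{k>\tau_j:|X_k-X_{\tau_j}|>2L_0\}$. Conditioning at each $\tau_j$ and using Lemma \ref{tree}, we get
$$\E_R\Sigma_\zeta\lesssim\E_R\#\{j:\tau_j<\zeta\}.$$
Consider the intervals $H_a=[aL_0,(a+1)L_0]\subset[-\Lambda,K]$, $a\in\mathbb Z$. There are $\lesssim\Lambda$ of them. Let $V_a$ be the number of passages of $X_k$ from above $H_a$ to below $H_a$ before time $T(K)$. If $\tau_{j+1}<\zeta$, some $H_a$ is crossed between $\tau_j$ and $\tau_{j+1}$. The number of upward crossings of $H_a$ is at most $V_a+1$, and at most $V_a$ if $a\le-2$. Hence
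$$\#\{j:\tau_j<\zeta\}\le K+2+2\sum_aV_a.$$

By the second bound in Lemma \ref{ruin}, whenever the process is above $H_a$, the conditional probability of a further downward crossing before $T(K)$ is at most $1-c/(K+|a|L_0)$. Thus $\E_RV_a\lesssim(K+|a|)\,\PP_R(V_a\ge1)$. If $a\ge-1$, then $|a|\le K$. If $a\le-2$, the first bound in Lemma \ref{ruin} gives $\PP_R(V_a\ge1)\lesssim K/|a|$. In both cases $\E_RV_a\lesssim K$, and we sum over $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tail}]
Take $B_0$ large. The only cell of $\DD_0$ is $R=W$. It is doubling, $\PP_R=\omega$, and $X_0\ge-C$ by \eqref{comp}. If $u(x)=0$ and $\M\omega(x)\le M$, then \eqref{jensen} and \eqref{comp} give $X_k\le\log M+C$ for all $k$. So $T(X_0+K)=\infty$ for $K=\log M+C'$, and $J(x)\le\Sigma_\infty=\Sigma(X_0+K)$. Now apply Theorem \ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
It suffices to work in a fixed doubling cell $R$ with $\ell(R)<1$. By Theorem \ref{key}, every $\Sigma(a)$ is finite a.e. Applying that theorem in the cell $Q_{T(a)}$, we find an absolute $C_3$ such that
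$$\PP_R\big(\Sigma(a+K)-\Sigma(a)\le C_3K^2\,\big|\,\mathcal F_{T(a)}\big)\ge\tfrac12,\qquad K\ge1.$$
On $\{T(a)=\infty\}$ this holds trivially. Let $a_j=e^{j^2}$ and $m_j=\lfloor\log_2j\rfloor$. Dividing $[a_{j-1},a_j]$ into $m_j$ equal parts, we get
$$\PP_R\big(\Sigma(a_j)-\Sigma(a_{j-1})\le C_3a_j^2/m_j\,\big|\,\mathcal F_{T(a_{j-1})}\big)\ge2^{-m_j}\ge1/j.$$
The event on the left belongs to $\mathcal F_{T(a_j)}$. By L\'evy's conditional Borel--Cantelli lemma, it occurs infinitely often a.e. By Theorem \ref{key} and the first Borel--Cantelli lemma, $\Sigma(a_{j-1})\le j^4a_{j-1}^2$ for all large $j$, a.e. So at almost every point there are infinitely many $j$ with
$$\Sigma(a_j)\le Ca_j^2/\log\log a_j.$$

Take such a point $x$ with $u(x)=0$ and $J(x)=\infty$. Since $J(x,\ell_k)\le J(x,\ell_0)+\Sigma_k$, all the times $T(a_j)$ are finite. Put $r_j=\ell_{T(a_j)}$ and $\psi(t)=\sqrt{t\log\log t}$. Then $r_j\to0$, and for infinitely many $j$,
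\begin{equation}\label{lil}
\log\frac{N(x,r_j)}{r_j}\ge a_j-C\ge2c_0\,\psi(J(x,r_j)),
\end{equation}
with an absolute $c_0\in(0,1)$.

Suppose that $\log\Theta(x,s)\le c_0\psi(J(x,s))$ for all small $s$. Since $\beta\le1$ and $\psi'(t)\to0$ as $t\to\infty$, we have $\psi(J(x,s))\le\psi(J(x,r))+\frac12\log(r/s)$ for small $s<r$. Then \eqref{jensen} gives $N(x,r)\lesssim r\exp(c_0\psi(J(x,r)))$, which contradicts \eqref{lil}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(a) and (b)]
Let $f$ map $\{|z|>1\}$ conformally onto the exterior of a von Koch curve $\Gamma$, with $f(\infty)=\infty$ and $f(\{|z|=2\})\subset B(0,1/2)$. It extends to a quasisymmetric map of the plane, so $\omega$ is doubling. Every disc of radius $r\le1$ centered on $\Gamma$ contains three points of $\Gamma$ spanning a triangle of width $\gtrsim r$. Hence $\beta\gtrsim1$ and $J(x,r)\approx\log(1/r)$. By Makarov's theorem, $\limsup_{r\to0}\omega(B(x,r))/h_C(r)<\infty$ a.e. This proves (a).

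For (b), let $\omega_m$ be the harmonic measure at $\infty$ of the curve $\Gamma_m=f(\{|z|=1+2^{-m}\})$. It is the image of normalized arc length, and it is doubling uniformly in $m$. Let $x=f((1+2^{-m})\xi)$ with $|\xi|=1$. If $r\ge C|x-f(\xi)|$ with $C$ large, quasisymmetry shows that every point of $\Gamma\cap B(x,r)$ is within a small multiple of $r$ from $\Gamma_m$. So again $\beta(x,r)\gtrsim1$. Since $|x-f(\xi)|\lesssim2^{-cm}$, we can choose $m\approx t$, $m\ge t$, such that $J>t$ on $\Gamma_m$.

By quasisymmetry and Koebe's theorem,
$$\M\omega_m(x)\lesssim\max_{0\le k\le m}|f'((1+2^{-k})\xi)|^{-1}.$$
Since $\log f'(1/z)$ is a Bloch function, $-\log|f'((1+2^{-k})\xi)|$ differs by a bounded amount from a dyadic martingale $Y_k(\xi)$ with bounded increments and $Y_0=0$, see \cite{Ma2}. Let $K=\log M-C$, and stop $Y_k$ at time $m$ or on leaving $[-A\sqrt m,K]$, where $A$ is a large constant. By optional stopping, the probability that it does not leave through the top is $\gtrsim K/\sqrt m$. If it leaves through the bottom, then by Doob's inequality it stays negative up to time $m$ with conditional probability at least $1/2$. Thus $\omega_m(\{\M\omega_m\le M\})\gtrsim\log M/\sqrt t$.
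\end{proof}

\section{Higher dimensions: the logarithmic rate and its sharpness}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Fix a ball $B$ of radius $r_0\le1$ with $p\notin20B$, and let $M\ge100\,r_0^{-1}\sup_{11B}u$. For $x\in B$ put
$$r_M(x)=\inf\{r>0:N(x,s)\le Ms\text{ for all }s\in[r,10r_0]\}.$$
Then $r_M\le M^{-1}\sup_{11B}u$. For small $\delta>0$ let $d(y)=\inf_{x\in B}(r_M(x)+\delta+|x-y|)$. On $3B$ we have $d\le\frac52r_0$, so $\rho=d/100$ is admissible. Given $y\in3B$, choose $x\in B$ with $r_M(x)+|x-y|\le d(y)$. Then $\sup_{B(y,8\rho(y))}u\lesssim N(x,4d(y))\le4Md(y)$. So $D_\rho\lesssim M$. Applying Lemma \ref{beta} and letting $\delta\to0$, we get
$$\int_B\int_{r_M(x)}^{r_0/10}\beta(x,t)^2\,\Theta(x,t)^2\,\frac{dt}t\,d\omega(x)\lesssim M^2.$$
By Fatou's lemma, for a.e.\ $x\in B$ there are $C_x<\infty$ and $M_j\to\infty$ such that $r_j=r_{M_j}(x)$ satisfies $I(x,r_j)\le C_xM_j^2$. If $I(x)=\infty$, then $r_j>0$, and so $N(x,r_j)=M_jr_j$.

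Assume also that $u(x)=0$ and that $\Theta(x,s)^2\le\ve I(x,s)$ for all small $s$, where $\ve\le1$. Then $-s\,\partial_sI\le I$, so $I(x,s)\le(r/s)I(x,r)$ for small $s<r$. By \eqref{jensen}, $N(x,r)\lesssim r\sqrt{\ve I(x,r)}$. Taking $r=r_j$, we see that $\ve\gtrsim1/C_x$. This is the first assertion.

Finally, suppose that $J(x)=\infty$ and that $J^{-a}\le\Theta\le J^a$ at all small scales, with $0<a<1/4$. Then $I(x,r)\gtrsim J(x,r)^{1-2a}$ for small $r$. So $I(x)=\infty$ and $\Theta^2/I\to0$, which can only happen on a null set.
\end{proof}

For Theorem \ref{sharp}(c) we build a Cantor set from two patterns. One tends to raise the density and the other to lower it, and each ball receives the pattern that corrects its current density. Constructions steered by the current harmonic measure or potential appear in \cite{LV,DJJ}, and the comparison \eqref{markov} below goes back to \cite{Ca}.

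We need the following theorem of Wolff \cite{W2} for $n=2$, and of Lewis, Verchota and Vogel \cite{LVV} for general $n\ge2$: \emph{there are $\alpha>0$ and a bounded NTA domain in $\R^{n+1}$ whose harmonic measure vanishes on all sets of Hausdorff dimension at most $n+2\alpha$.} After an inversion and a similarity, we obtain a compact set $A\subset B(0,1/2)$ with two properties. Every ball $B(y,t)$ with $y\in A$ and $t\le1$ contains a ball of radius $ct$ lying in $A$. The harmonic measure $\sigma$ of $\R^{n+1}\setminus A$, with pole at a fixed $e\in\partial B(0,2)$, satisfies $\sigma\ll\HH^{n+2\alpha}$.

\begin{proof}[Proof of Theorem \ref{sharp}(c)]
For small $\lambda>0$ consider the patterns
$$Z_-=\{z\in10\lambda\,\mathbb Z^{n+1}:\overline B(z,\lambda)\subset A\},\qquad
Z_+=\lambda^{\frac{n-1/2}{n+1}}\,\mathbb Z^{n+1}\cap B(0,1/2).$$
Each has $\approx d^{-n-1}$ points in a lattice of mesh $d$, where $d\ge10\lambda$ and $d^{n+1}\le\lambda^{n-1/2}$. Let $\BB_0=\{\overline B(0,1)\}$. We obtain $\BB_{k+1}$ by replacing each $\overline B(y,\lambda^k)\in\BB_k$ by its children $\overline B(y+\lambda^kz,\lambda^{k+1})$, where $z$ runs over one of the two patterns. The balls $4B$, $B\in\BB_k$, are disjoint, and each lies in the parent of $B$. Let $F_k=\bigcup\BB_k$ and $F=\bigcap_kF_k$. Fix $p$ with $|p|=4$, and let $\omega_k$ and $\omega$ be the harmonic measures of the complements of $F_k$ and $F$. The rule is that
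$$\text{$B\in\BB_k$ receives $Z_-$ if $\omega_k(B)\ge\lambda^{nk}$, and $Z_+$ otherwise.}$$
In Steps 1--3, constants depend neither on the patterns chosen nor on $\lambda$, unless indicated.

\emph{Step 1: content.} Let $s=n-3/4$, and let $\mu$ be the probability measure on $F$ that splits mass equally among children. For small $\lambda$, a ball of $\BB_k$ has mass at most $\lambda^{ks}$. A ball of radius $t\in[\lambda^{k+1},\lambda^k]$ meets at most one ball of $\BB_k$, and contains a fraction $\lesssim(d+t\lambda^{-k})^{n+1}\lesssim(t\lambda^{-k})^s$ of its mass. So $\mu(B(x,t))\lesssim t^s$ and $\HH^s_\infty(F)\gtrsim1$. The same holds, after rescaling, in every $B\in\BB_k$. By Lemma \ref{bourgain},
\begin{equation}\label{hit}
\text{Brownian motion from $2B$ hits $F$ before leaving $3B$ with probability $\ge c$.}
\end{equation}

Suppose that $B$ receives $Z_-$, and rescale it to be the unit ball. For $y\in A$ and $C\lambda\le t\le1$ we have $\mu(B(y,t))\gtrsim t^{n+1}$, while $\mu(B(x,t'))\lesssim t^{n+1-s}(t')^s$ for $t'\le t$. Hence $\HH^s_\infty(F\cap B(y,t))\gtrsim t^s$. Iterating Lemma \ref{bourgain}, we see that Brownian motion from $y\in A$ leaves $B(y,\Lambda\lambda)$ before hitting $F$ with probability $\lesssim\Lambda^{-c}$, for $1\le\Lambda\le1/\lambda$.

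\emph{Step 2: transition probabilities.} Let $B'$ be a child of $B\in\BB_k$. Let $h_{B'}(y)$ be the probability that Brownian motion from $y$ hits $F$ before leaving $3B$, and first does so in $B'$. Cut a path from $p$ at its successive visits to $\partial(2B)$ that are separated by exits from $3B$. This gives $\omega(B')=\int h_{B'}\,d\nu$, for a measure $\nu$ on $\partial(2B)$ independent of $B'$. By Harnack's inequality and \eqref{hit},
\begin{equation}\label{markov}
q(B'):=\omega(B')/\omega(B)\approx h_{B'}(e_B),
\end{equation}
where $e_B\in\partial(2B)$ corresponds to $e$. A path from $e_B$ reaches $2B'$ inside $3B$, avoiding the other children, with probability bounded below in terms of $\lambda$. So $q(B')\ge c_\lambda>0$. In the same way, $\omega_l(B')\ge c_\lambda\omega_l(B)$ for $l>k$.

\emph{Step 3: drift.} Let $B_k(x)\in\BB_k$ contain $x$, and put $X_k=\log(\lambda^{-nk}\omega(B_k(x)))$. With respect to normalized $\omega$, the conditional mean of $X_{k+1}-X_k$ on $B\in\BB_k$ is
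$$\delta(B)=\sum_{B'}q(B')\log\big(\lambda^{-n}q(B')\big).$$
If $B$ receives $Z_+$, then $\delta(B)\ge\log(\lambda^{-n}/\#Z_+)\ge1$ for small $\lambda$.

Suppose that $B$ receives $Z_-$, and rescale it to be the unit ball. Call $B'$ heavy if $q(B')\ge\lambda^{n+\alpha}$. There are at most $\lambda^{-n-\alpha}$ heavy children. So the $\Lambda\lambda$-neighborhood $V$ of their union has $\HH_\infty^{n+2\alpha}(V)\lesssim\Lambda^{n+2\alpha}\lambda^\alpha$. Since $\sigma\ll\HH^{n+2\alpha}$, we get $\sigma(V)\to0$ uniformly as $\lambda\to0$, for fixed $\Lambda$. A path that reaches $F\cap B$ has already hit $A$. By \eqref{markov} and Step 1,
$$\ve:=\sum_{B'\text{ heavy}}q(B')\lesssim\sigma(V)+\Lambda^{-c}.$$
Choose $\Lambda$ large and then $\lambda$ small. We obtain
$$\delta(B)\le\big(n\ve-\alpha(1-\ve)\big)\log(1/\lambda)\le-1.$$
From now on $\lambda$ is fixed, and constants may depend on it.

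\emph{Step 4: the rule sees almost the true density.} Put $\widetilde X_k=\log(\lambda^{-nk}\omega_k(B_k(x)))$ and $m=\lceil C\log k\rceil$, with $C$ large. By \eqref{hit}, a path that has hit a ball of $\BB_k$ leaves its ancestor in $\BB_{k-m}$ before hitting $F$ with probability at most $(1-c)^m\le k^{-2}$. Hence
$$\sum_{B\in\BB_{k-m}}|\omega(B)-\omega_k(B)|\le2k^{-2}.$$
The balls of $\BB_{k-m}$ for which $\omega_k(B)/\omega(B)\notin[\frac12,2]$ thus have total $\omega$-measure at most $4k^{-2}$. By Step 2, the remaining $m$ generations change this ratio by a factor of at most $c_\lambda^{-m}$. So by the Borel--Cantelli lemma, for a.e.\ $x$ there is $k_0$ such that
\begin{equation}\label{see}
|X_k-\widetilde X_k|\le C\log k\qquad\text{for }k\ge k_0.
\end{equation}

\emph{Step 5: conclusion.} The martingale $Y_k=X_k-\sum_{j<k}\delta(B_j(x))$ has bounded increments. By Azuma's inequality, $|Y_k-Y_i|>k-i+a$ has probability at most $2e^{-ca}$. So for a.e.\ $x$ and all large $k$,
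$$|Y_k-Y_i|\le k-i+C\log k\qquad\text{for all }i<k.$$
Let $i$ be the last index in $[k_0,k)$ with $\widetilde X_i<0$, or $i=k_0$ if there is none. By \eqref{see}, $X_i\le C\log k$ for large $k$. For $i<j<k$ the ball $B_j(x)$ receives $Z_-$, so $\delta(B_j(x))\le-1$. Therefore $X_k\le C\log k$. The symmetric argument gives $X_k\ge-C\log k$.

If $\lambda^{k+1}\le r\le\lambda^k$, then $B_{k+2}(x)\subset B(x,r)\subset2B_k(x)$. Hence $\Theta(x,r)\approx e^{X_k}$, and $|\log\Theta(x,r)|\lesssim\log\log(1/r)$ for small $r$. Moreover, every hyperplane is at distance $\gtrsim r$ from some child of $B_{k+2}(x)$, and by Step 2 this child has measure $\gtrsim\omega(B(x,r))$. Thus $\beta(x,r)\gtrsim1$ and $J(x,r)\approx\log(1/r)$.
\end{proof}

\end{document}
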